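\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amssymb,amsthm,amsmath}
\usepackage{a4wide}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\lo}{\lambda_{\mathrm{o}}}
\newcommand{\lev}{\lambda_{\mathrm{e}}}

\title[Optimality of half-balls]{Optimality of half-balls for the sum of first eigenvalues in a ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By means of a two-point rearrangement, we prove that in every dimension $N\geq 2$ the sum of the first Dirichlet eigenvalues of two disjoint open subsets of a ball is smallest for two half-balls, and only for them. The same method solves this partition problem in spherical shells and in rectangular boxes.
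\end{abstract}
\maketitle

\section{Introduction and main result}\label{sec:intro}

For a nonempty bounded open set $D\subset\mathbb{R}^N$, let $\lambda_1(D)\leq\lambda_2(D)\leq\dots$ be the eigenvalues of the Dirichlet Laplacian in $D$. Given a bounded domain $\Omega$, consider the optimal partition problem
\begin{equation}\label{eq:L}
\mathfrak{L}(\Omega):=\inf\left\{\frac{\lambda_1(D_1)+\lambda_1(D_2)}{2}:~ D_1,D_2\subset\Omega \text{ open and nonempty},~ D_1\cap D_2=\emptyset\right\}.
\end{equation}
This is the two-cell case of the problem studied by \textsc{Conti, Terracini, \& Verzini} \cite{CTV} and \textsc{Caffarelli \& Lin} \cite{CL}, to whom we refer for the existence and regularity of minimizers. It describes the segregation of two strongly repelling Bose--Einstein condensates, see \cite{CLLL}.

If the mean in \eqref{eq:L} is replaced by the maximum, then the infimum equals $\lambda_2(\Omega)$ and is attained by the nodal domains of a second eigenfunction, see, e.g., \cite{HHT}. Hence $\mathfrak{L}(\Omega)\leq\lambda_2(\Omega)$. Equality is exceptional. \textsc{Helffer \& Hoffmann-Ostenhof} \cite{HH} observed, for planar domains, that the inequality is strict as soon as the positive and negative parts of some second eigenfunction have different $L^2$-norms.

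Consider now a ball. Its second eigenfunctions are odd, so this obstruction is absent, and two half-balls are the natural candidate for \eqref{eq:L}. The computations of \textsc{Bogosel \& Bonnaillie-No\"el} \cite{BB} support the conjecture that $\mathfrak{L}=\lambda_2$ for the disc and for the square; see also the survey \cite{BH}. To our knowledge, neither case has been proved. The general lower bounds are not sharp. In the unit disc, where $\lambda_2\approx14.68$, the orthogonality of the two ground states gives $\mathfrak{L}\geq(\lambda_1+\lambda_2)/2\approx10.23$, and the Faber--Krahn inequality gives $\mathfrak{L}\geq2\lambda_1\approx11.57$.

The closest sharp results concern other spaces. Two hemispheres are optimal on the sphere, by the inequality of \textsc{Friedland \& Hayman} \cite{FH}, and two half-planes are optimal for the planar harmonic oscillator, as shown by \textsc{Royo-Letelier} \cite{RL}. In both settings, symmetrization reduces the problem to a one-parameter family of caps or half-spaces. In a ball there is no such reduction: after spherical symmetrization, the opening angle of a cell is still an unknown function of the radius.

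The aim of this article is to prove the conjecture in all dimensions. Our approach is related to the work of \textsc{Benedikt, Bobkov, Dhara, \& Girg} \cite{BBDG} on second eigenfunctions of the fractional Laplacian, which in turn builds on \cite{BK}. There, a sign-changing function is polarized, that is, its values are sorted on pairs of mirror points. This operation controls the positive and negative parts separately, and a function for which both parts have Rayleigh-type quotients at most $\lambda_2$ is shown to be a second eigenfunction. In problem \eqref{eq:L}, only the \emph{mean} of the two quotients is controlled, and that lemma no longer applies. We show that polarization, performed on pairs of antipodal points, supplies the missing information.

By a spherical shell we mean a set $\{R_0<|x|<R_1\}\subset\mathbb{R}^N$ with $N\geq2$ and $0<R_0<R_1$.

\begin{theorem}\label{thm}
Let $\Omega$ be a ball or a spherical shell in $\mathbb{R}^N$, $N\geq2$. Then any disjoint nonempty open sets $D_1,D_2\subset\Omega$ satisfy
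\begin{equation}\label{eq:main}
\lambda_1(D_1)+\lambda_1(D_2)\geq2\lambda_2(\Omega).
\end{equation}
Equality holds if and only if $D_1$ and $D_2$ are, up to sets of zero capacity, the two halves into which some hyperplane through the centre cuts $\Omega$.

Inequality \eqref{eq:main} also holds if $\Omega$ is a Cartesian product of intervals, balls, and spherical shells. In this case, equality holds if and only if $D_1=\{\xi>0\}$ and $D_2=\{\xi<0\}$, up to sets of zero capacity, for some second eigenfunction $\xi$ of $\Omega$.
\end{theorem}

Since power means increase with the exponent, the same partitions minimize $\lambda_1(D_1)^q+\lambda_1(D_2)^q$ for every $q\geq1$. A consequence for the Fu\v{c}\'ik spectrum is given in Remark~\ref{rem:fucik}.

Theorem~\ref{thm} follows from an inequality valid in every centrally symmetric domain. We call a function $v$ even if $v(-x)=v(x)$, and odd if $v(-x)=-v(x)$. If $\Omega=-\Omega$, we denote by $\lo$ the smallest eigenvalue with an odd eigenfunction, and by $\lev$ the smallest eigenvalue above $\lambda_1$ with an even eigenfunction. We write $v^\pm:=\max\{\pm v,0\}$.

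\begin{theorem}\label{thm:gen}
Let $\Omega=-\Omega$ be a bounded domain, and let $u\in H_0^1(\Omega)$ satisfy $\|u^+\|_{L^2(\Omega)}=\|u^-\|_{L^2(\Omega)}>0$. Then
\begin{equation}\label{eq:gen}
\int_\Omega|\nabla u|^2\,dx\geq\min\left\{\lo,\frac{\lambda_1+\lev}{2}\right\}\int_\Omega u^2\,dx.
\end{equation}
If equality holds, then $u$ is an odd eigenfunction associated with $\lo$.
\end{theorem}

Thus $\mathfrak{L}(\Omega)=\lambda_2(\Omega)$ whenever
\begin{equation}\label{eq:G}
\lev-\lambda_1\geq2(\lo-\lambda_1).
\end{equation}

We briefly describe the proof, which is completed in Section~\ref{sec:proof}. Suppose that $u$ violates \eqref{eq:gen}. The splitting of $u$ into its even and odd parts gives one constraint on $u$. Polarization turns $u$ into two even functions with the same total energy, which gives a second constraint (Section~\ref{sec:pol}). Together, these constraints are incompatible with the equality of the norms of $u^+$ and $u^-$. The device of applying the spectral gap for even functions to the modulus of an odd function is due to \textsc{Lata\l a \& Oleszkiewicz} \cite{LO}, who used it for the Khinchin--Kahane inequality. It remains to check \eqref{eq:G}, which is done in Section~\ref{sec:ball}. One step there is an infinitesimal analogue of an idea of \cite{BBDG}: reflecting a radial eigenfunction in a hyperplane that misses the centre produces a nonradial competitor. No regularity of the sets $D_1$, $D_2$ is needed anywhere.

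\section{Preliminaries}

In Sections~\ref{sec:frame}--\ref{sec:pol}, $\Omega=-\Omega$ is an arbitrary bounded domain.

\subsection{Functional framework}\label{sec:frame}
We denote by $(\cdot,\cdot)$ and $\|\cdot\|$ the scalar product and the norm of $L^2(\Omega)$. Let $\varphi>0$ be the first eigenfunction of $\Omega$ with $\|\varphi\|=1$. It is even, because $\lambda_1$ is simple. For $v\in H_0^1(\Omega)$, set
$$
Q(v):=\int_\Omega|\nabla v|^2\,dx-\lambda_1\int_\Omega v^2\,dx.
$$
If $F\in W^{1,\infty}(\Omega)$, then $\varphi F\in H_0^1(\Omega)$, and testing the equation for $\varphi$ with $\varphi F^2$ gives
\begin{equation}\label{eq:gs}
Q(\varphi F)=\int_\Omega\varphi^2|\nabla F|^2\,dx.
\end{equation}

Even and odd functions are orthogonal both in $L^2(\Omega)$ and in $H_0^1(\Omega)$. Let
$$
\delta:=\min\left\{\lo-\lambda_1,\frac{\lev-\lambda_1}{2}\right\}>0,
$$
so that \eqref{eq:gen} reads $Q(u)\geq\delta\|u\|^2$. Expanding in eigenfunctions, we obtain
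\begin{align}
\label{eq:odd}
Q(v)&\geq(\lo-\lambda_1)\|v\|^2\geq\delta\|v\|^2 &&\text{for odd } v\in H_0^1(\Omega),\\
\label{eq:even}
Q(v)&\geq2\delta\left(\|v\|^2-(v,\varphi)^2\right) &&\text{for even } v\in H_0^1(\Omega).
\end{align}

We also recall the following fact, see \cite[Section 3.3]{HP}. If $D\subset\Omega$ is open, then a function from $H_0^1(\Omega)$ belongs to $H_0^1(D)$ if and only if its quasi-continuous representative vanishes in $\Omega\setminus D$ outside a set of zero capacity.

\subsection{Second eigenvalue}\label{sec:second}
Assume that \eqref{eq:G} holds. Then $\lev>\lo$. Hence $\lambda_2=\lo=\lambda_1+\delta$, and every second eigenfunction is odd. The next lemma reduces the partition problem to Theorem~\ref{thm:gen}.

\begin{lemma}\label{lem:reduction}
Assume that $\Omega$ satisfies \eqref{eq:G} and the conclusions of Theorem~\ref{thm:gen}. Then \eqref{eq:main} holds for all disjoint nonempty open sets $D_1,D_2\subset\Omega$. Equality holds if and only if $D_1=\{\xi>0\}$ and $D_2=\{\xi<0\}$, up to sets of zero capacity, for some second eigenfunction $\xi$.
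\end{lemma}
\begin{proof}
Let $u_i\in H_0^1(D_i)$ be a nonnegative first eigenfunction of $D_i$ with $\|u_i\|=1$, extended by zero. The function $u:=u_1-u_2$ satisfies $u^+=u_1$ and $u^-=u_2$. Therefore, by \eqref{eq:gen},
$$
\lambda_1(D_1)+\lambda_1(D_2)=\int_\Omega|\nabla u|^2\,dx\geq2\lambda_2.
$$

Suppose that equality holds. Then $u$ is a second eigenfunction, which we denote by $\xi$. Since $\xi^+\in H_0^1(D_1)$ and $\xi^-\in H_0^1(D_2)$, the sets $\{\xi>0\}\setminus D_1$ and $\{\xi<0\}\setminus D_2$ have zero capacity. The open set $D_1\cap\{\xi<0\}$ lies in the second of them, so it is empty. Moreover, $\xi$ takes both signs in every neighbourhood of each of its zeros in $\Omega$, by analyticity and the strong maximum principle. Hence $D_1\subset\{\xi>0\}$. In the same way, $D_2\subset\{\xi<0\}$.

Conversely, suppose that $D_1$ and $D_2$ coincide with $\{\xi>0\}$ and $\{\xi<0\}$ up to sets of zero capacity. Then $\xi^+\in H_0^1(D_1)$ and $\xi^-\in H_0^1(D_2)$. Both functions have the Rayleigh quotient $\lambda_2$, so \eqref{eq:main} is an equality.
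\end{proof}

\subsection{Polarization}\label{sec:pol}
The classical polarization sorts the values of a function on pairs of points symmetric about a hyperplane, see \cite{BS}. We sort them on pairs $\{x,-x\}$, and keep the larger and the smaller value as two separate functions. For $u\in H_0^1(\Omega)$, let $\bar u(x):=u(-x)$ and
\begin{equation}\label{eq:Mm}
M:=\max\{u,\bar u\},\qquad m:=\min\{u,\bar u\}.
\end{equation}
If $u_{\mathrm e}:=(u+\bar u)/2$ and $u_{\mathrm o}:=(u-\bar u)/2$ are the even and odd parts of $u$, then
\begin{equation}\label{eq:Mm2}
M=u_{\mathrm e}+|u_{\mathrm o}|,\qquad m=u_{\mathrm e}-|u_{\mathrm o}|.
\end{equation}

\begin{lemma}\label{lem:pol}
The functions $M$ and $m$ are even and belong to $H_0^1(\Omega)$. Moreover,
$$
\|M^\pm\|^2+\|m^\pm\|^2=2\|u^\pm\|^2
\quad\text{and}\quad
Q(M)+Q(m)=2Q(u).
$$
\end{lemma}
\begin{proof}
Evenness is clear from \eqref{eq:Mm}. Since $|u_{\mathrm o}|\in H_0^1(\Omega)$, the identities \eqref{eq:Mm2} show that $M,m\in H_0^1(\Omega)$. At almost every point, the pair $(M,m)$ is a permutation of $(u,\bar u)$, and $(\nabla M,\nabla m)$ is a permutation of $(\nabla u,\nabla\bar u)$. The claimed identities follow by integration.
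\end{proof}

The equality of the norms of $u^+$ and $u^-$ will be used through the function
$$
\Theta(a,b):=\frac{(a+b)|a+b|+(a-b)|a-b|}{2},\qquad a\in\mathbb{R},~b\geq0.
$$
Indeed, \eqref{eq:Mm2} and Lemma~\ref{lem:pol} give
\begin{equation}\label{eq:Theta}
\int_\Omega\Theta(u_{\mathrm e},|u_{\mathrm o}|)\,dx=\frac12\int_\Omega\big(M|M|+m|m|\big)\,dx=\|u^+\|^2-\|u^-\|^2.
\end{equation}

\begin{lemma}\label{lem:point}
Let $0<c<T$, $z>0$, $a\in\mathbb{R}$, and $b\geq0$. Then
\begin{equation}\label{eq:point}
\Theta(a,b)+\frac{T}{c}\,a^2+\frac{c}{T}\,b^2-4z(Ta+cb)+4cTz^2\geq0.
\end{equation}
If equality holds, then $(T+c)\,b\geq2cTz$.
\end{lemma}
\begin{proof}
We have $\Theta(a,b)=2ab$ for $|a|\leq b$, and $\Theta(a,b)=\operatorname{sign}(a)(a^2+b^2)$ for $|a|>b$.

Let $a\geq-b$. Then $\Theta(a,b)\geq2ab$, with equality only for $a\leq b$. Hence the left-hand side of \eqref{eq:point} is at least
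$$
\frac{(Ta+cb-2cTz)^2}{cT}\geq0.
$$
Equality in \eqref{eq:point} requires $a\leq b$ and $Ta+cb=2cTz$, which yields $(T+c)b\geq2cTz$.

Let $a<-b$. Then the left-hand side of \eqref{eq:point} equals
$$
(T-c)\left(\frac{a^2}{c}-\frac{b^2}{T}\right)-4z(Ta+cb)+4cTz^2.
$$
All three terms are positive, since $|a|>b$ and $T>c$.
\end{proof}

\subsection{Eigenvalues in balls and shells}\label{sec:ball}
Let $N\geq2$, and let $\Omega$ be either the ball $\{|x|<R_1\}$, in which case we put $R_0:=0$, or the shell $\{R_0<|x|<R_1\}$. We write $r=|x|$ and $I=(R_0,R_1)$, and we identify radial functions with their profiles.

We recall the standard facts given by separation of variables and Sturm--Liouville theory. The space $L^2(\Omega)$ has an orthogonal basis of eigenfunctions $g_{l,n}(r)Y(x/r)$, where $l\geq0$, $n\geq1$, and $Y$ is a spherical harmonic of degree $l$. The radial factor solves
\begin{equation}\label{eq:ode}
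g''+\frac{N-1}{r}\,g'-\frac{l(l+N-2)}{r^2}\,g+\lambda_{l,n}\,g=0\quad\text{in } I.
\end{equation}
It has exactly $n-1$ zeros in $I$. These zeros are simple, as are the zero at $R_1$ and, for a shell, the zero at $R_0$. For a ball, $g_{l,n}/r^l$ is smooth and nonzero at the origin. The eigenvalue $\lambda_{l,n}$ is strictly increasing in each index, and $\lambda_{l,1}$ is the minimum of the Rayleigh quotient among the functions $g(r)Y(x/r)\in H_0^1(\Omega)$ with $Y$ of degree $l$. Since $Y$ has the parity of $l$, we have
\begin{equation}\label{eq:ident}
\lambda_1=\lambda_{0,1},\qquad\lo=\lambda_{1,1},\qquad\lev=\min\{\lambda_{2,1},\lambda_{0,2}\}.
\end{equation}

For a ball, the next two lemmas are known properties of zeros of Bessel functions, see \cite[Chapter XV]{W} and \cite{EL}. We give direct proofs which cover shells as well.

The first proof is an infinitesimal form of the off-centre reflection of \cite{BBDG}; compare also \cite{FFTW}. If $v$ is even in $x_i$ and $\sigma_a$ is the reflection in the hyperplane $\{x_i=a\}$, then $(v-v\circ\sigma_a)/(2a)\to\partial_iv$ as $a\to0$. We apply this operation in two orthogonal directions, and then keep one nodal piece of the result.

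\begin{lemma}\label{lem:radial}
We have $\lambda_{2,1}\leq\lambda_{0,2}$. Consequently, $\lev=\lambda_{2,1}$.
\end{lemma}
\begin{proof}
Let $v=g_{0,2}$, let $\rho$ be its zero in $I$, and choose the sign so that $v>0$ in $(\rho,R_1)$. By \eqref{eq:ode},
$$
-\partial_1\partial_2v=w(r)\,\frac{x_1x_2}{r^2},\qquad\text{where}\quad w:=\frac{v'}{r}-v''=\lambda_{0,2}\,v+\frac{N}{r}\,v'.
$$
Thus $w(\rho)>0$ and $w(R_1)<0$. For a shell we also have $w(R_0)<0$, because $v<0$ in $(R_0,\rho)$.

Let $(r_1,r_2)$ be the component of $\{r\in I: w(r)>0\}$ containing $\rho$. Put $A:=\{r_1<|x|<r_2\}$ if $r_1>0$, and $A:=\{|x|<r_2\}$ if $r_1=0$. The latter can happen only for a ball. The function $\partial_1\partial_2v$ is smooth in $\overline{A}$, vanishes on $\partial A$, and solves the same Helmholtz equation as $v$. Its restriction to $A$, extended by zero, therefore belongs to $H_0^1(\Omega)$ and has the Rayleigh quotient $\lambda_{0,2}$. Since $x_1x_2/r^2$ is a spherical harmonic of degree $2$, the claim follows.
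\end{proof}

The second proof uses monotonicity properties of quotients of eigenfunctions, of the kind employed by \textsc{Ashbaugh \& Benguria} \cite{AB}.

\begin{lemma}\label{lem:gap}
We have $\lambda_{2,1}-\lambda_1>2(\lo-\lambda_1)$. In particular, balls and spherical shells satisfy \eqref{eq:G}.
\end{lemma}
\begin{proof}
Let $g:=g_{2,1}>0$, $G:=g/\varphi$, and $\gamma:=\lambda_{2,1}-\lambda_1$.

\textit{Step 1. The function $p:=\varphi'/(r\varphi)$ is strictly decreasing in $I$.}
Set
$$
E:=r^N\big((\varphi')^2+\lambda_1\varphi^2\big)+Nr^{N-1}\varphi\varphi'.
$$
Using \eqref{eq:ode} with $l=0$, we find that
$$
r^{N+1}\varphi^2p'=-E,\qquad E'=2r^{N-1}(\varphi')^2.
$$
We have $E(R_0)\geq0$, and $\varphi$ is not constant on any interval. Hence $E>0$ in $I$, and so $p'<0$.

\textit{Step 2. We have $0<G'<2G/r$ in $I$.}
Put $h:=g/r^2$, so that $h''+(N+3)h'/r+\lambda_{2,1}h=0$. Consider the Wronskians
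\begin{align*}
W_1&:=r^{N-1}(g'\varphi-g\varphi')=r^{N-1}\varphi^2G',\\
W_2&:=r^{N+3}(h'\varphi-h\varphi')=r^{N+3}\varphi^2\,(G/r^2)'.
\end{align*}
Both vanish at $R_0$ and $R_1$, and
\begin{equation}\label{eq:W}
W_1'=r^{N-1}g\varphi\left(\frac{2N}{r^2}-\gamma\right),\qquad W_2'=-r^{N+3}h\varphi\,(\gamma+4p).
\end{equation}
The factors $2N/r^2-\gamma$ and $\gamma+4p$ are strictly decreasing, the latter by Step~1. Since $W_1'$ and $W_2'$ have zero integral over $I$, each factor is first positive and then negative. It follows that $W_1>0$ and $W_2<0$ in $I$, which proves the claim.

\textit{Step 3.} Integrating the first identity in \eqref{eq:W} over $I$, we get
\begin{equation}\label{eq:int}
\gamma\int_\Omega\varphi^2G\,dx=2N\int_\Omega\varphi^2\,\frac{G}{r^2}\,dx.
\end{equation}
Consider the odd functions $F_i:=\sqrt{G(r)}\,x_i/r$, $i=1,\dots,N$. By Step~2,
$$
\sum_{i=1}^NF_i^2=G,\qquad\sum_{i=1}^N|\nabla F_i|^2=\frac{(G')^2}{4G}+(N-1)\frac{G}{r^2}<N\frac{G}{r^2}.
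$$
The function $G/r^2$ is decreasing and has a finite limit at $R_0$, so $F_i\in W^{1,\infty}(\Omega)$. We apply \eqref{eq:odd} and \eqref{eq:gs} to each $\varphi F_i$, sum over $i$, and use \eqref{eq:int}. This gives
$$
(\lo-\lambda_1)\int_\Omega\varphi^2G\,dx<N\int_\Omega\varphi^2\,\frac{G}{r^2}\,dx=\frac{\gamma}{2}\int_\Omega\varphi^2G\,dx,
$$
which is the required inequality. Condition \eqref{eq:G} now follows from Lemma~\ref{lem:radial}.
\end{proof}

We conclude this section with the product domains.

\begin{lemma}\label{lem:product}
Symmetric intervals satisfy \eqref{eq:G}. If two centrally symmetric bounded domains $\Omega'$ and $\Omega''$ satisfy \eqref{eq:G}, then so does $\Omega'\times\Omega''$.
\end{lemma}
\begin{proof}
For an interval, $\lo=4\lambda_1$ and $\lev=9\lambda_1$, so \eqref{eq:G} reads $8\geq6$.

Let $\alpha:=\lo-\lambda_1$ and $\beta:=\lev-\lambda_1$ refer to the product, and let $\alpha',\beta'$ and $\alpha'',\beta''$ be the same quantities for the factors. The product has a basis of eigenfunctions of the form $v'\otimes v''$, where $v'$ and $v''$ are eigenfunctions of definite parity. Such a function is even exactly when the two parities agree. Therefore
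$$
\alpha=\min\{\alpha',\alpha''\},\qquad\beta=\min\{\beta',\beta'',\alpha'+\alpha''\}\geq2\alpha.\qedhere
$$
\end{proof}

\section{Proofs of Theorems \ref{thm} and \ref{thm:gen}}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:gen}]
We normalize $u$ so that $\|u^+\|=\|u^-\|=1$. Then
$$
\|u_{\mathrm e}\|^2+\|u_{\mathrm o}\|^2=\|u\|^2=2.
$$
Assume that
\begin{equation}\label{eq:assume}
Q(u)\leq2\delta.
\end{equation}
Both assertions of the theorem will follow once we show that \eqref{eq:assume} is an equality and that $u$ is an odd eigenfunction associated with $\lo$. Set
$$
c:=(u_{\mathrm e},\varphi),\qquad T:=(|u_{\mathrm o}|,\varphi)\geq0.
$$
Replacing $u$ by $-u$ if necessary, we may assume that $c\geq0$.

We first apply \eqref{eq:even} to $u_{\mathrm e}$ and \eqref{eq:odd} to $u_{\mathrm o}$. This gives
$$
Q(u)=Q(u_{\mathrm e})+Q(u_{\mathrm o})\geq2\delta\left(\|u_{\mathrm e}\|^2-c^2\right)+\delta\|u_{\mathrm o}\|^2=\delta\left(2+\|u_{\mathrm e}\|^2-2c^2\right).
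$$
In view of \eqref{eq:assume}, we obtain the first constraint
\begin{equation}\label{eq:first}
\|u_{\mathrm e}\|^2\leq2c^2.
\end{equation}

Next, we apply \eqref{eq:even} to the polarized functions $M$ and $m$. By \eqref{eq:Mm2}, we have $(M,\varphi)=c+T$ and $(m,\varphi)=c-T$. Lemma~\ref{lem:pol} then yields
$$
2Q(u)=Q(M)+Q(m)\geq2\delta\left(4-(c+T)^2-(c-T)^2\right)=4\delta\left(2-c^2-T^2\right).
$$
In view of \eqref{eq:assume}, we obtain the second constraint
\begin{equation}\label{eq:second}
c^2+T^2\geq1.
\end{equation}

We claim that $c=0$. Suppose that $c>0$, and consider two cases.

\textit{Case I: $c\geq T$.} Since $m\leq u$, we have $m^-\not\equiv0$. Thus the Cauchy--Schwarz inequality gives
$$
0\leq c+T=(M,\varphi)\leq\|M^+\|,\qquad0\leq c-T=(m,\varphi)<(m^+,\varphi)\leq\|m^+\|.
$$
Squaring, adding, and using Lemma~\ref{lem:pol}, we arrive at
$$
2(c^2+T^2)<\|M^+\|^2+\|m^+\|^2=2,
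$$
which contradicts \eqref{eq:second}.

\textit{Case II: $0<c<T$.} We apply Lemma~\ref{lem:point} with $a=u_{\mathrm e}(x)$, $b=|u_{\mathrm o}(x)|$, and $z=\varphi(x)$, and integrate over $\Omega$. The integral of $\Theta$ vanishes by \eqref{eq:Theta}. Hence
\begin{equation}\label{eq:S}
S:=\frac{T}{c}\,\|u_{\mathrm e}\|^2+\frac{c}{T}\,\|u_{\mathrm o}\|^2-4cT\geq0.
\end{equation}
On the other hand, $\|u_{\mathrm e}\|^2+\|u_{\mathrm o}\|^2=2\leq2(c^2+T^2)$ by \eqref{eq:second}. Since $T/c-c/T>0$, the constraint \eqref{eq:first} gives
\begin{equation}\label{eq:S2}
S\leq\left(\frac{T}{c}-\frac{c}{T}\right)\|u_{\mathrm e}\|^2+\frac{2c}{T}(c^2+T^2)-4cT
\leq\left(\frac{T}{c}-\frac{c}{T}\right)2c^2+\frac{2c^3}{T}-2cT=0.
\end{equation}
Consequently, $S=0$, and equality holds in \eqref{eq:point} almost everywhere in $\Omega$. By Lemma~\ref{lem:point},
$$
|u_{\mathrm o}|\geq\varepsilon\varphi\quad\text{a.e.\ in }\Omega,\qquad\text{where}\quad\varepsilon:=\frac{2cT}{T+c}>0.
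$$
The function $\max\{-\varepsilon,\min\{u_{\mathrm o}/\varphi,\varepsilon\}\}$ belongs to $H^1_{\mathrm{loc}}(\Omega)$ and takes only the values $\pm\varepsilon$. Its gradient therefore vanishes, and it is a nonzero constant because $\Omega$ is connected. This is impossible, since the function is odd.

Both cases are excluded, so $c=0$. Then $u_{\mathrm e}=0$ by \eqref{eq:first}, that is, $u$ is odd. Now \eqref{eq:odd} and \eqref{eq:assume} give
$$
2\delta\geq Q(u)\geq2(\lo-\lambda_1)\geq2\delta.
$$
Hence $Q(u)=2\delta$, and $u$ minimizes the Rayleigh quotient among odd functions. It is therefore an eigenfunction associated with $\lo$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm}]
After a translation, we may assume that $\Omega=-\Omega$. Every domain in the statement satisfies \eqref{eq:G}, by Lemmas~\ref{lem:gap} and~\ref{lem:product}. Thus Theorem~\ref{thm:gen} and Lemma~\ref{lem:reduction} give \eqref{eq:main} and identify the optimal pairs with the pairs $\{\xi>0\}$, $\{\xi<0\}$, where $\xi$ is a second eigenfunction.

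If $\Omega$ is a ball or a shell, then the second eigenfunctions are odd and $\lambda_2=\lambda_{1,1}$ by \eqref{eq:ident}. They are exactly the functions $g_{1,1}(r)\,(x\cdot\nu)/r$ with $\nu\in\mathbb{R}^N\setminus\{0\}$. Since $g_{1,1}$ has no zeros in $I$, the sets $\{\xi>0\}$ and $\{\xi<0\}$ are the two halves of $\Omega$ separated by the hyperplane $\{x\cdot\nu=0\}$.
\end{proof}

\begin{remark}\label{rem:fucik}
Let $\Omega$ be as in Theorem~\ref{thm}, and let $u\in H_0^1(\Omega)$ be a sign-changing solution of the Fu\v{c}\'ik problem $-\Delta u=\alpha u^+-\beta u^-$. The Rayleigh quotients of $u^+$ and $u^-$ equal $\alpha$ and $\beta$, respectively. Applying Theorem~\ref{thm:gen} to $u^+/\|u^+\|-u^-/\|u^-\|$, we find that $\alpha+\beta\geq2\lambda_2$, with equality only if $\alpha=\beta=\lambda_2$. In other words, the nontrivial part of the Fu\v{c}\'ik spectrum lies above the line $\alpha+\beta=2\lambda_2$ and touches it at exactly one point.
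\end{remark}

\begin{remark}
The inequality in Lemma~\ref{lem:gap} is strict, and $\lambda_1$, $\lo$, $\lev$ are monotone under inclusion. Hence $\mathfrak{L}(\Omega)=\lambda_2(\Omega)$ also for every centrally symmetric domain lying between two sufficiently close concentric balls. In the plane, it suffices that the ratio $R$ of their radii satisfies
$$
R^2\leq\frac{j_{0,1}^2+j_{2,1}^2}{2j_{1,1}^2}\approx1.095,
$$
where $j_{l,1}$ is the first positive zero of the Bessel function $J_l$. This covers all regular polygons with an even number of sides, at least twelve. We do not know whether $\mathfrak{L}(\Omega)=\lambda_2(\Omega)$ for every centrally symmetric convex domain.
\end{remark}

\end{document}
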